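\documentclass[10pt]{article}
\usepackage{a4}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\II}{\mathbf{I}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\title{Sums, products and a sharp Gauss sum estimate\\ for finite fields of fixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix a prime $p$ and let $q=p^n$. Let $\Gamma$ be a multiplicative subgroup of $\F_q$ whose intersection with each proper subfield has index at least $q^{\delta}$ in $\Gamma$. We show that additive character sums over $\Gamma$ save a factor $q^{c\delta^{2+\epsilon}}$, and that there is cancellation as soon as $q^{\delta}\geq\exp((\log q)^{1/2+\epsilon})$. The exponents $2$ and $1/2$ are best possible. Earlier savings were exponentially small in $1/\delta$. The proof rests on a new sum-product theorem for general finite fields.
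\end{abstract}

\section{Introduction}

Let $F=\F_q$, where $q=p^n$ and $n\geq 2$. For $A\subset F$, write $AA$ for the set of products of two elements of $A$, and $kA$ for the set of sums of $k$ elements of $A$.

The sum-product principle of Bourgain, Katz and Tao \cite{BKT} says that a set which grows slowly under both operations must resemble a subfield. For sets which avoid subfields, Katz and Shen \cite{KS}, Roche-Newton \cite{RN}, and Li and Roche-Newton \cite{LRN} bounded $\max\{|A+A|,|AA|\}$ from below, with exponents $20/19$, $15/14$ and $12/11$ respectively. Larger exponents follow from the incidence theorem of Lewko \cite{LewST} and Miao and Xie \cite{MX}, for sets which are small in terms of $p$.

The best known application of this principle is to Gauss sums. For a subgroup $\Gamma\subset F^*$, put
$$N(\Gamma):=\min_G\,[\Gamma:\Gamma\cap G],$$
where $G$ runs over the proper subfields of $F$. Throughout, $\psi$ is a non-trivial additive character of $F$. Extending the prime field result of Bourgain, Glibichuk and Konyagin \cite{BGK}, Bourgain and Chang \cite{BC} proved the following.

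\begin{theorem}\label{thm:BC}
For every $\delta>0$ there is $c(\delta)>0$ such that, if $N(\Gamma)\geq q^{\delta}$, then
$$\Big|\sum_{x\in\Gamma}\psi(x)\Big|\ll_{\delta}|\Gamma|\,q^{-c(\delta)}.$$
\end{theorem}

The proofs iterate a sum-product estimate, and each iteration multiplies the number of summands. In all explicit versions known to us (see \cite{BG}, and \cite{Shk} for prime fields), $c(\delta)$ is therefore exponentially small in $1/\delta$, and no cancellation is obtained unless $\log|\Gamma|\gg\log q/\log\log q$.

Our main result finds the true dependence on $\delta$, and the true range of cancellation, in every fixed characteristic. Here and below,
$$\ell:=\log 2n,\qquad\text{so that }\ell\ll\log\log q .$$

\begin{theorem}\label{thm:main}
Let $p$ be a prime and let $\epsilon>0$. There are $c,C>0$, depending only on $p$ and $\epsilon$, such that every subgroup $\Gamma\subset F^*$ with $N(\Gamma)=q^{\delta}$ satisfies both
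\begin{equation}\label{main1}
\Big|\sum_{x\in\Gamma}\psi(x)\Big|\leq C|\Gamma|\,q^{-c\delta^{2+\epsilon}}
\end{equation}
and
\begin{equation}\label{main2}
\Big|\sum_{x\in\Gamma}\psi(x)\Big|\leq C|\Gamma|\,q^{-c\delta^{2}/\ell^{10}}.
\end{equation}
In particular, for fixed $p$ and $q\to\infty$, the sum is $o(|\Gamma|)$ whenever
$$N(\Gamma)\geq\exp\big((\log q)^{1/2}(\log\log q)^{6}\big).$$
\end{theorem}

In place of the iteration we use the following sum-product theorem. It allows $A$ to be an extremely sparse subset of the subspace containing it, and it is uniform in $p$.

\begin{theorem}\label{thm:span}
Suppose that a non-empty set $A\subset F^*$ satisfies $|AA|\leq K|A|$ and lies in an $\F_p$-subspace of dimension at most $4n/5$. Then there are a proper subfield $G$ and $x\in F^*$ with
$$|A\cap xG|\geq(2K)^{-C\ell^5}|A|,$$
where $C$ is an absolute constant.
\end{theorem}

It leads to a lower bound for $\log|kA|$ which is linear in $k$, where iteration gives one which is logarithmic in $k$.

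\begin{theorem}\label{thm:SP}
There is an absolute constant $c_0>0$ with the following property. Let $A\subset F^*$ be non-empty, and suppose that
\begin{equation}\label{hyp}
|AA|\leq\tfrac12N^{c_0/\ell^5}|A|\qquad\text{and}\qquad|A\cap xG|\leq|A|/N
\end{equation}
for all proper subfields $G$ and all $x\in F^*$. Then, for all $k\geq1$,
$$|kA|\gg\min\{N^{ck/\ell^5},\,q^{c}\}.$$
If $B\subset F^*$ also satisfies \eqref{hyp}, then
$$\Big|\sum_{a\in A}\sum_{b\in B}\psi(ab)\Big|\ll|A||B|\exp\Big(-\frac{c(\log N)^2}{\ell^{10}\log q}\Big).$$
Here $c>0$ and the implied constants depend only on $p$.
\end{theorem}

\subsection{Some remarks concerning Theorem \ref{thm:main}}

\emph{The theorem is sharp.} Let $Q$ be a power of $p$, let $a\geq2$, and take $q=Q^{a(a+1)}$. Put $G_1=\F_{Q^a}$, $G_2=\F_{Q^{a+1}}$ and $\Gamma=G_1^*G_2^*$. A proper subfield $G$ fails to contain some $G_i$, and then
$$[\Gamma:\Gamma\cap G]\geq[G_i^*:G_i^*\cap G]\geq Q^{a/2}.$$
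Since also $|\Gamma|\leq Q^{2a+1}$, we have $\frac{1}{2(a+1)}\leq\delta\leq\frac2a$.

Now $F=G_1\otimes_{\F_Q}G_2$. Given non-zero $\F_Q$-linear forms $\Lambda_i:G_i\to\F_Q$ and a non-trivial character $\psi_0$ of $\F_Q$, there is thus a character $\psi$ with $\psi(xy)=\psi_0(\Lambda_1(x)\Lambda_2(y))$ for $x\in G_1$, $y\in G_2$. Averaging first over $y$ gives
$$\frac1{|\Gamma|}\sum_{z\in\Gamma}\psi(z)\geq\frac{Q^{a-1}-1}{Q^a-1}-\frac1{Q^{a+1}-1}\geq\frac1{3Q}\geq\frac13q^{-6\delta^2}.$$
So the exponent $2$ cannot be lowered. Taking $Q=p$ and $a\to\infty$, we obtain subgroups with $\log N(\Gamma)\gg(\log q)^{1/2}$ and with a sum of size at least $|\Gamma|/(3p)$. So the exponent $1/2$ cannot be lowered either.

\emph{Incomplete sums} can be treated too. The next statement shows that a maximal length linear recurrence sequence of order $n$ over $\F_p$ is equidistributed on every window of length $\exp(\sqrt n\,\log^6n)$.

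\begin{corollary}\label{cor}
If $g$ generates $F^*$ and $1\leq M<q$, then
$$\Big|\sum_{j=1}^M\psi(g^j)\Big|\ll M\exp\Big(-\frac{c(\log M)^2}{\ell^{10}\log q}\Big),$$
with constants depending only on $p$.
\end{corollary}

\emph{The dependence on $p$} comes mainly from the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao \cite{GGMT1,GGMT2}. Nothing is proved here for prime fields, nor about the exponent for $\max\{|A+A|,|AA|\}$.

Ben-Sasson and Ron-Zewi \cite{BZ} saw that polynomial Freiman--Ruzsa bounds turn non-concentration on subspaces into estimates for bilinear sums; see also \cite{LewV} for recent work on subspace-evasive sets and extractors. The sharp exponent requires the quantitatively optimal form of this step in Lemma \ref{lem:LO}. Other borrowed ideas are credited where they are used.

\subsection{Notation}

Subspaces and dimensions are taken over $\F_p$. We write $X\ll Y$ if $|X|\leq CY$ for a constant $C$. Constants are absolute in Section 3, may depend on $p$ in Section 4, and may depend on $p$ and $\epsilon$ in Section 5. Random variables have finite range. Entropy and mutual information, with natural logarithms, are denoted by $\HH$ and $\II$.

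For subspaces $X,W$ of $F$ and $g\in F^*$, put
$$e(X,W):=\dim X-\dim(X\cap W),\qquad\rho(X,W):=e(X,W)+e(W,X),$$
and $\rho_W(g):=\rho(W,gW)$. Then $\rho$ is a metric, invariant under multiplication by $F^*$. Hence $\rho_W(g^{-1})=\rho_W(g)$ and $\rho_W(gh)\leq\rho_W(g)+\rho_W(h)$.

\section{Preliminary results}

This section lists the results that will be quoted. The first combines the Pl\"unnecke--Ruzsa inequality with Ruzsa's covering lemma (see \cite{TV}).

\begin{lemma}\label{lem:PR}
Let $A,S,X\subset F^*$ be non-empty. If $|AA|\leq K|A|$, then the product set of $i$ copies of $A$ and $j$ copies of $A^{-1}$ has size at most $K^{i+j}|A|$. Also, $X$ is covered by at most $|XS|/|S|$ dilates of $SS^{-1}$.
\end{lemma}

For random variables $Y,Z$ in an abelian group, let
$$d[Y;Z]:=\HH(Y'-Z')-\tfrac12\HH(Y)-\tfrac12\HH(Z),$$
where $Y',Z'$ are independent copies of $Y,Z$. This quantity is non-negative and symmetric, and it satisfies the triangle inequality. We need two forms of the Balog--Szemer\'edi--Gowers theorem, taken from \cite[Appendix A]{GGMT1} and \cite[Section 1.4]{Tao}.

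\begin{lemma}\label{lem:BSG}
(a) If $Z=Y_1+Y_2$, then
$$\sum_z\mathbb{P}(Z=z)\,d[(Y_1|Z=z);(Y_2|Z=z)]\leq3\II(Y_1;Y_2)+2\HH(Z)-\HH(Y_1)-\HH(Y_2).$$
(b) Let $\nu$ be a symmetric probability measure on a finite abelian group, with $\|\nu*\nu\|_2\geq\|\nu\|_2/K$ for some $K\geq2$. Then there are a set $B$ and an element $x$ with $|B+B|\leq K^C|B|$, $|B|\leq K^C\|\nu\|_2^{-2}$ and $\nu(B+x)\geq K^{-C}$, where $C$ is absolute.
\end{lemma}

Next is the polynomial Freiman--Ruzsa theorem \cite[Theorems 1.1 and 1.3]{GGMT2}. Here $U_V$ is uniformly distributed on $V$.

\begin{lemma}\label{lem:PFR}
There is a constant $C_p$ such that the following hold in every finite $\F_p$-vector space.

(a) For each random variable $Y$ there is a subspace $V$ with $d[Y;U_V]\leq C_p\,d[Y;Y]$.

(b) If $|B+B|\leq K|B|$, then $B$ is covered by at most $(2K)^{C_p}$ cosets of a subspace of size at most $|B|$.
\end{lemma}

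The last result is needed only for \eqref{main1}. A basis $e_1,\dots,e_n$ of $F$ and a vector $x\in\mathbb{R}^n$ define a \emph{filtration} $f=(f_s)_{s\in\mathbb{R}}$, where $f_s$ is the span of $\{e_i:x_i\geq s\}$. Any two filtrations $f,f'$ can be written in a common basis, with vectors $x,x'$, and the Euclidean length $\dist(f,f'):=|x-x'|$ does not depend on the choice of basis. The group $F^*$ acts on filtrations by isometries.

This space is the vectorial building of $GL_n(\F_p)$, and it is a complete CAT(0) space \cite{Cornut}. We use the following standard properties of such spaces \cite{Sturm}.

\begin{lemma}\label{lem:CAT}
(a) Two filtrations $f,f'$ have a unique midpoint $m$, and for every filtration $h$,
$$\dist(m,h)^2\leq\tfrac12\dist(f,h)^2+\tfrac12\dist(f',h)^2-\tfrac14\dist(f,f')^2.$$
(b) In any quadrilateral, the sum of the squares of the two diagonals is at most the sum of the squares of the four sides.

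(c) A random filtration $M$ has a barycentre $\bar M$. With $\Var M:=\E\dist(M,\bar M)^2$, every filtration $h$ satisfies
$$\E\dist(M,h)^2\geq\Var M+\dist(\bar M,h)^2.$$
\end{lemma}

\section{Proof of Theorem \ref{thm:span}}

The plan is to find a subspace $W$ which is nearly fixed by many ratios of elements of $A$. We then pass to ratios $g$ for which a long progression $1,g,g^2,\dots$ nearly fixes $W$, and show that every such $g$ lies in a proper subfield.

\subsection{A canonical subspace}

Let $U$ be a random subspace of $F$ with distribution $\pi$, and put $\phi_\pi(X):=\E\dim(X\cap U)$. Then
\begin{equation}\label{super}
\phi_\pi(X)+\phi_\pi(X')\leq\phi_\pi(X+X')+\phi_\pi(X\cap X').
\end{equation}
So, for $\lambda>0$, the subspaces maximising $\phi_\pi(X)-\lambda\dim X$ are closed under sums. Let $W_\lambda(\pi)$ be the largest of them. These subspaces form a Harder--Narasimhan filtration, as in \cite{FW}. Note that $W_\lambda(g\pi)=gW_\lambda(\pi)$ for $g\in F^*$.

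\begin{lemma}\label{lem:HN}
Let $W=W_\lambda(\pi)$ and let $X$ be any subspace.

(a) $\phi_\pi(X)-\phi_\pi(X\cap W)\leq\lambda e(X,W)$, with strict inequality unless $X\subset W$.

(b) $\phi_\pi(X+W)-\phi_\pi(X)\geq\lambda e(W,X)$.

(c) $\lambda\dim W\leq\E\dim U$.

(d) $W_\lambda(\pi)$ decreases as $\lambda$ increases. For $\lambda\leq1$, it contains the intersection of all the values of $U$.

(e) If $\pi,\pi'$ are the empirical distributions of two $T$-tuples which differ in one entry, then $W_{\lambda+1/T}(\pi')\subset W_\lambda(\pi)$.
\end{lemma}

\begin{proof}
For (a) and (b), use \eqref{super} and compare $W$ with $X+W$ and with $X\cap W$ respectively. For (c), compare $W$ with $\{0\}$.

If $X=W_{\lambda'}(\pi')$, then comparing $X$ with $X\cap W$ gives
$$\phi_{\pi'}(X)-\phi_{\pi'}(X\cap W)\geq\lambda'e(X,W).$$
With $\pi'=\pi$ and $\lambda'\geq\lambda$, part (a) now gives $X\subset W$. In the setting of (e), replacing $\pi'$ by $\pi$ alters the left side by at most $e(X,W)/T$, so (a) applies again. Finally, if $X$ lies in every value of $U$, then the left side of (a) equals $e(X,W)$, and so $X\subset W$ when $\lambda\leq1$.
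\end{proof}

\subsection{Sampling}

The next lemma is an almost-periodicity theorem for subspaces. Its last step is the pigeonhole argument of Croot and Sisask \cite{CS}. Their appeal to the law of large numbers is replaced by an argument which resamples one entry, in the manner of \cite{BE}.

\begin{lemma}\label{lem:sample}
Let $A$ be as in Theorem \ref{thm:span}. Let $0<\eta\leq1/10$ and $L>0$, put $T=(50\lceil L/\eta\rceil)^2$, and suppose that
$$\max\{1,\log_p(|A|/K^T)\}\geq ne^{-L}.$$
Then there are a subspace $W$, with $ne^{-L}/2\leq\dim W\leq8n/9$, and a set $S\subset A$, with $|S|\geq|A|/(2K^T)$, such that
$$\rho_W(g)\leq20\eta\dim W\qquad\text{for all }g\in SS^{-1}.$$
\end{lemma}

\begin{proof}
Let $V\supset A$ be a subspace of dimension at most $4n/5$. Choose $a_1,\dots,a_T\in A$ uniformly and independently, and put $U_i=a_i^{-1}V$. Let $\pi$ be the distribution of $U_1$, and let $\hat\pi$ be the empirical distribution of $(U_1,\dots,U_T)$. Write
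$$\hat W_\lambda:=W_\lambda(\hat\pi),\qquad m(\lambda):=\E\dim\hat W_\lambda,\qquad\Delta(\lambda):=m(\lambda)-m(\lambda+1/T).$$

First we check that $m(1)\geq ne^{-L}$. By Lemma \ref{lem:HN}(d), $\hat W_1\supset\bigcap_iU_i\ni1$, so $m(1)\geq1$. Let $t\in A$ be uniform and independent of the $a_i$, and put $b_i=ta_i$. As $b_i\in AA$,
$$\HH(t|b_1,\dots,b_T)\geq(T+1)\log|A|-T\log|AA|\geq\log(|A|/K^T).$$
But $t^{-1}$ lies in $\bigcap_ib_i^{-1}V$, which is a dilate of $\bigcap_iU_i$. Hence $m(1)\geq\log_p(|A|/K^T)$ as well.

Next, put $\Phi_\lambda(X)=\phi_\pi(X)-\lambda\dim X$. We claim that
\begin{equation}\label{excess}
\max_X\Phi_\lambda(X)-\E\,\Phi_\lambda(\hat W_\lambda)\leq\Delta(\lambda).
\end{equation}
For fixed $X$ we have $\phi_\pi(X)=\E\phi_{\hat\pi}(X)$. So, by the definition of $\hat W_\lambda$ and by symmetry,
$$\max_X\Phi_\lambda(X)\leq\E\dim(\hat W_\lambda\cap U_1)-\lambda m(\lambda).$$
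Form $\hat W'_\lambda$ in the same way as $\hat W_\lambda$, after replacing $U_1$ by an independent copy. Then
$$\E\,\Phi_\lambda(\hat W_\lambda)=\E\dim(\hat W'_\lambda\cap U_1)-\lambda m(\lambda).$$
Both $\hat W_\lambda$ and $\hat W'_\lambda$ contain $\hat W_{\lambda+1/T}$, by Lemma \ref{lem:HN}(d) and (e). Subtracting gives \eqref{excess}.

Let $\tau=T^{-1/2}$, and split $[9/10,1]$ into $\lceil L/\eta\rceil$ intervals of length $5\tau$. Since $m(9/10)\leq e^Lm(1)$, one of these intervals $[\alpha,\alpha+5\tau]$ satisfies
$$m(\alpha+5\tau)\geq(1-\eta)D,\qquad\text{where }D:=m(\alpha).$$
As $m$ is decreasing, the integral of $\Delta$ over each of $[\alpha,\alpha+\tau]$ and $[\alpha+3\tau,\alpha+4\tau]$ is at most $\eta D/T$. These two intervals therefore contain points $\lambda_1$ and $\lambda_2$ respectively with $\Delta(\lambda_i)\leq\tau\eta D$.

Set $W:=W_{\alpha+2\tau}(\pi)$ and $w:=\dim W$. Then $w\leq8n/9$ by Lemma \ref{lem:HN}(c). Parts (a) and (b) of that lemma give, for every $X$,
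\begin{align*}
\Phi_{\lambda_2}(X\cap W)-\Phi_{\lambda_2}(X)&\geq\tau e(X,W),\\
\Phi_{\lambda_1}(X+W)-\Phi_{\lambda_1}(X)&\geq\tau e(W,X).
\end{align*}
By \eqref{excess}, both $\E\,e(\hat W_{\lambda_2},W)$ and $\E\,e(W,\hat W_{\lambda_1})$ are at most $\eta D$. The first bound shows that
$$w\geq m(\lambda_2)-\eta D\geq(1-2\eta)D\geq ne^{-L}/2.$$
The second then shows that
$$\E\,\rho(\hat W_{\lambda_1},W)=2\,\E\,e(W,\hat W_{\lambda_1})+m(\lambda_1)-w\leq4\eta D\leq5\eta w.$$

Call $\mathbf a\in A^T$ good if the corresponding subspace $\hat W_{\lambda_1}$ is within $10\eta w$ of $W$. At least half of all tuples are good. For $t\in A$, the tuple $t\mathbf a$ lies in $(AA)^T$. So there is a tuple $\mathbf b$ for which the set
$$S:=\{t\in A:t^{-1}\mathbf b\text{ is a good element of }A^T\}$$
has size at least $|A|/(2K^T)$. Let $Z$ be the subspace obtained by applying $W_{\lambda_1}$ to the empirical distribution of $(b_i^{-1}V)_{i\leq T}$. For $t\in S$, the subspace corresponding to $t^{-1}\mathbf b$ is $tZ$, and so $\rho(Z,t^{-1}W)\leq10\eta w$. The triangle inequality completes the proof.
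\end{proof}

\subsection{Long geometric progressions}

Let $J=2^l$ be the least power of $2$ with $J\geq20n$. Apply Lemma \ref{lem:sample} with $L=\log n$ and $\eta=1/(400l)$, so that $T\ll\ell^4$. Write $w=\dim W$.

We pigeonhole on dyadic powers; compare \cite{CRS}. Put $R=AA^{-1}$. By Lemma \ref{lem:PR}, the set $RR$ is covered by $K^5$ dilates of $R$. By induction, $\{x^{2^i}:x\in R\}$ is covered by $K^{5i}$ dilates of $R$. Moreover, $R$ is covered by $2K^{T+3}$ dilates of $SS^{-1}$. Since $A$ lies in a dilate of $R$, there is a subset $A_1\subset A$ with
$$|A_1|\geq|A|\prod_{0\leq i<l}(2K^{5i+T+3})^{-1}\geq(2K)^{-C\ell^5}|A|$$
such that, for each $i<l$, the set $\{a^{2^i}:a\in A_1\}$ lies in a single dilate of $SS^{-1}$.

Let $g\in A_1A_1^{-1}$. Then $\rho_W(g^{2^i})\leq40\eta w$ for $i<l$. Writing $j$ in binary, we get $\rho_W(g^j)\leq w/10$, and hence
$$\dim(W\cap g^jW)\geq\tfrac{19}{20}w\qquad(0\leq j<J).$$
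Let $\pi$ now be the empirical distribution of $(g^jW)_{0\leq j<J}$, and let $\frac9{10}\leq\lambda\leq\frac{19}{20}$. Since $\phi_\pi(W)\geq\lambda w$, the subspace $W_\lambda(\pi)$ is non-zero. By Lemma \ref{lem:HN}(c), its dimension is less than $n$. The range of $\lambda$ has length at least $n/J$, so for some such $\lambda$ we have
$$X:=W_\lambda(\pi)=W_{\lambda+1/J}(\pi).$$
After reordering, the tuples defining $\pi$ and $g\pi$ differ in one entry. Lemma \ref{lem:HN}(e) therefore gives $X\subset W_\lambda(g\pi)=gX$. So $X$ is a non-zero proper $\F_p(g)$-subspace of $F$, and $\F_p(g)\neq F$.

Thus, for any $x\in A_1$, the set $x^{-1}A_1$ lies in the union of the proper subfields. There are fewer than $n$ of these, and Theorem \ref{thm:span} follows after increasing $C$. \qed

\section{Proof of Theorem \ref{thm:SP}}

In this section we show that a measure which gives little weight to subspaces spreads out, under convolution, at the fastest rate that this hypothesis permits.

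\subsection{Random linear combinations}

Let $X=(X_1,\dots,X_k)$ be a tuple of random elements of a finite $\F_p$-vector space. No independence is assumed. For $u\in\F_p^k$, write $uX=\sum_iu_iX_i$. Let $h(X)$ be the average of $\HH(uX)$ over all $u\in\F_p^k$.

\begin{lemma}\label{lem:structure}
There are a random variable $\omega$, jointly distributed with $X$, and subspaces $V_\omega$, such that $\omega$ determines every $X_i$ modulo $V_\omega$, and
\begin{equation}\label{cost}
\II(X;\omega)\ll h(X),\qquad\E\log|V_\omega|\ll h(X).
\end{equation}
The implied constants do not depend on $k$.
\end{lemma}

\begin{proof}
Write $h=h(X)$. It is enough to find $\omega$ and $V_\omega$ which satisfy \eqref{cost} and
\begin{equation}\label{halve}
\E_\omega\,h(X\bmod V_\omega\,|\,\omega)\leq h/2.
\end{equation}
Indeed, this step can be repeated, conditionally on $\omega$ and in the quotient by $V_\omega$. The costs in \eqref{cost} form a geometric series, and after $r$ steps the left side of \eqref{halve} is at most $2^{-r}h$. Every $k$-tuple $Y$ has $\HH(Y)\leq2kh(Y)$, since each coordinate vector of $\F_p^k$ is a difference of two uniformly distributed vectors. So, once $2^r\geq2k$, we may append $X\bmod V_\omega$ to $\omega$ at a further cost of at most $h$.

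To obtain \eqref{halve} we use three nearly pairwise independent variables satisfying a linear relation, as in the endgame of \cite{GGMT1}. Let $u_1,u_2,\dots\in\F_p^k$ be uniform, and independent of each other and of $X$. Put $\omega_j=(u_i,u_iX)_{i\leq j}$ and $h_j=\E\,h(X|\omega_j)$. Then $h_0=h$ and
$$I_j:=h_j-h_{j+1}=\II(u_{j+1}X;u_{j+2}X\,|\,u_{j+1},u_{j+2},\omega_j)\geq0.$$
Fix an integer $M\geq48+24C_p$, and choose $j<2M$ with $I_j+I_{j+1}\leq h/M$.

Write $(uX)_i$ for $uX$ conditioned on the value of $\omega_i$. Let $u,u'$ be uniform, and independent of each other and of $(X,\omega_i)$. Taking $u_{i+1}=u+u'$ and averaging Lemma \ref{lem:BSG}(a), we obtain
\begin{equation}\label{bsg}
\E\,d[(uX)_{i+1};(u'X)_{i+1}]\leq3I_i.
\end{equation}
The entropy terms cancel because $u$, $u'$ and $u+u'$ are all uniform. Each of $u,u'$ separately is independent of $\omega_{i+1}$. So the case $i=j$, with the triangle inequality, gives
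$$s:=\E\,d[(uX)_{j+1};(uX)_{j+1}]\leq6I_j$$
for uniform $u$ independent of $\omega_{j+1}$.

Now take $u,u'$ as above with $i=j+1$. Conditioning does not increase entropy, and it lowers the entropy of $(uX)_{j+1}$ by $I_{j+1}$ on average. Hence
$$\E\,d[(uX)_{j+1};(uX)_{j+2}]\leq s+I_{j+1}/2,$$
and the same holds for $u'$. Together with \eqref{bsg}, this yields
$$\E\,d[(uX)_{j+1};(u'X)_{j+1}]\leq2s+4I_{j+1}\leq12h/M.$$
Put $\omega=(\omega_{j+1},u')$, so that $\II(X;\omega)\leq2Mh$. Let $V_\omega$ be the subspace which Lemma \ref{lem:PFR}(a) attaches to $(u'X)_{j+1}$. Then
$$\E\,d[(uX)_{j+1};U_{V_\omega}]\leq(12+6C_p)h/M\leq h/4.$$
For any $Y$ and $V$,
$$d[Y;U_V]=\HH(Y\bmod V)+\tfrac12(\log|V|-\HH(Y)).$$
As $\HH(Y)\leq\HH(Y\bmod V)+\log|V|$, both $\HH(Y\bmod V)$ and $\log|V|-\HH(Y)$ are at most $2d[Y;U_V]$. This proves \eqref{cost} and \eqref{halve}.
\end{proof}

\subsection{Growth of sums}

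\begin{lemma}\label{lem:LO}
Let $\kappa,v>0$. Let $\mu$ be a probability measure on a finite $\F_p$-vector space, such that $\mu(V+x)\leq e^{-\kappa}$ for all $x$ and all subspaces $V$ with $\log|V|\leq v$. Then, for all $k$ and $z$,
$$\mu^{*k}(z)\leq\exp(-c\min\{k\kappa,v\}),$$
where $c>0$ depends only on $p$.
\end{lemma}

\begin{proof}
Suppose that $\mu^{*k}(z)=e^{-\theta}$. Let $X$ have distribution $\mu^{\otimes k}$ conditioned on $X_1+\dots+X_k=z$. Its relative entropy with respect to $\mu^{\otimes k}$ is $\theta$.

For $I\subset\{1,\dots,k\}$, the sum $\sum_{i\in I}X_i$ is a function of $(X_i)_{i\in I}$, and also a function of $(X_i)_{i\notin I}$. Its entropy is thus at most the mutual information of these two tuples. This is at most $\theta$, because $\mu^{\otimes k}$ is a product measure. Grouping the terms of $uX$ by their coefficients, we get $h(X)\leq(p-1)\theta$.

Apply Lemma \ref{lem:structure}. If $\E\log|V_\omega|>v/2$, then $\theta\gg v$. Otherwise, $\log|V_\omega|\leq v$ with probability at least $1/2$. For each such $\omega$, the distribution of $(X|\omega)$ is supported on a set of $\mu^{\otimes k}$-measure at most $e^{-k\kappa}$, and so its relative entropy is at least $k\kappa$. The average of this relative entropy over all $\omega$ equals $\theta+\II(X;\omega)\ll\theta$. Hence $\theta\gg k\kappa$.
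\end{proof}

For $\kappa>0$, call a non-empty set $A\subset F$ \emph{$\kappa$-spread} if $|A\cap V|\leq e^{-\kappa}|A|$ for every subspace $V$ of dimension at most $4n/5$.

\begin{lemma}\label{lem:spread}
If $q$ is large in terms of $p$, and $A,B\subset F$ are $\kappa$-spread, then
$$|kA|\geq\min\{e^{ck\kappa},q^c\}\quad\text{and}\quad\Big|\sum_{a\in A}\sum_{b\in B}\psi(ab)\Big|\leq|A||B|\,e^{-c\kappa^2/\log q}.$$
\end{lemma}

\begin{proof}
We may assume that $n\geq20$. Then every affine subspace of dimension at most $3n/4$ lies in a subspace of dimension at most $4n/5$. In particular, $\kappa\leq\log q$. Let $\mu$ be the uniform measure on $A$. The first claim is immediate from Lemma \ref{lem:LO}.

Put $k_0=\lceil(\log q)/\kappa\rceil$. If $\dim V\leq2n/3$, then Lemma \ref{lem:LO} applies in $F/V$ with $v=(\log q)/12$. It gives
\begin{equation}\label{quot}
\mu^{*k_0}(V+x)\leq q^{-c_1}\qquad\text{for all }x,
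\end{equation}
where $c_1>0$ depends only on $p$. Let $\nu_j$ be the distribution of a sum of $2^jk_0$ independent differences $a-a'$ of uniform elements of $A$. Each $\nu_j$ satisfies the bound in \eqref{quot}.

Let $J$ be a large constant. Since $q^{-1/2}\leq\|\nu_j\|_2\leq1$, there is $j<J$ with $\|\nu_j*\nu_j\|_2\geq q^{-1/J}\|\nu_j\|_2$. By Lemmas \ref{lem:BSG}(b) and \ref{lem:PFR}(b), there are $V$ and $x$ with
$$|V|\leq q^{C/J}\|\nu_j\|_2^{-2},\qquad\nu_j(V+x)\geq q^{-C/J},$$
where $C$ depends only on $p$. Choose $J$ so that $C/J<\min\{c_1,1/15\}$. Then $|V|>q^{2/3}$ by \eqref{quot}, and so $\|\nu_J\|_2^2\leq\|\nu_j\|_2^2\leq q^{-3/5}$.

Let $\nu'_J$ be the corresponding measure for $B$, and put $k=2^Jk_0$. Two applications of H\"older's inequality, followed by Cauchy--Schwarz and Parseval, give
$$\big|\E_{a\in A,\,b\in B}\,\psi(ab)\big|^{4k^2}\leq\sum_{x,y}\nu_J(x)\nu'_J(y)\psi(xy)\leq q^{1/2}\|\nu_J\|_2\|\nu'_J\|_2\leq q^{-1/10}.$$
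As $k\ll(\log q)/\kappa$, the second claim follows.
\end{proof}

\subsection{Conclusion of the proof}

Theorem \ref{thm:SP} is trivial for bounded $q$. Let $A$ satisfy \eqref{hyp}, and put $K=\frac12N^{c_0/\ell^5}$. Suppose that $\dim V\leq4n/5$ and that $A'=A\cap V$ has size $e^{-\kappa}|A|$. Then $|A'A'|\leq Ke^\kappa|A'|$, and Theorem \ref{thm:span} gives
$$1/N\geq e^{-\kappa}(2Ke^\kappa)^{-C\ell^5}.$$
We may assume that $C\geq1$, and then $\log N\leq2C\ell^5(\kappa+\log2K)$. With $c_0=1/(4C)$, it follows that $\kappa\geq c_0(\log N)/\ell^5$. So $A$ and $B$ are both $c_0(\log N)/\ell^5$-spread, and Lemma \ref{lem:spread} applies. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
Let $M'=\lfloor\sqrt M\rfloor$, $A=\{g,\dots,g^M\}$ and $B=\{g,\dots,g^{M'}\}$. For a proper subfield $G$, the order of $g$ modulo $G^*$ exceeds $\sqrt q\geq M'$. Also $|AA|\leq2|A|$ and $|BB|\leq2|B|$. So both sets satisfy \eqref{hyp} with $N=M'/2$, unless $\log M\ll\ell^5$, in which case the corollary is trivial. The sum to be estimated differs from $|B|^{-1}\sum_{a,b}\psi(ab)$ by at most $2M'$. Theorem \ref{thm:SP} now gives the result.
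\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Write $N=N(\Gamma)$. Estimate \eqref{main2} is trivial if $\log N\ll\ell^5$, and otherwise it is the case $A=B=\Gamma$ of Theorem \ref{thm:SP}.

For \eqref{main1}, the loss of $\ell^5$ in Section 3 has to be replaced by an arbitrarily small power of $1/\delta$. This takes two more lemmas. For a random element $Y$ of $\Gamma$, define its \emph{deficiency} to be
$$D(Y):=\log|\Gamma|-\HH(Y).$$

\subsection{Counting the elements which nearly fix a subspace}

The first lemma uses Hamidoune's isoperimetric method, which was adapted to field extensions in \cite{BSZ}.

\begin{lemma}\label{lem:atom}
Let $h>0$, and let $g$ be a random element of $F^*$. Suppose that $\E\,\rho_X(g)\leq h$ for some subspace $X$ with $2h\leq\dim X\leq n-2h$. Then there is a set $\Sigma$ with $\mathbb{P}(g\in\Sigma)\geq1/2$ which either is a proper subfield or has at most $p^{6h}$ elements.
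\end{lemma}

\begin{proof}
Call $X$ admissible if $2h\leq\dim X\leq n-2h$. The function
$$\Psi(X):=\E\,\rho_X(g)=2\,\E\,(\dim(X+gX)-\dim X)$$
satisfies $\Psi(X+X')+\Psi(X\cap X')\leq\Psi(X)+\Psi(X')$. It is unchanged when $X$ is dilated. It is also unchanged when $X$ is replaced by its orthogonal complement for the trace form, since $(gX)^\perp=g^{-1}X^\perp$.

Among the admissible subspaces which minimise $\Psi$, choose $X$ of least dimension. Then $\dim X\leq n/2$. Put $\Sigma_0=\{y\in F^*:\rho_X(y)\leq2h\}$. By Markov's inequality, $\mathbb{P}(g\in\Sigma_0)\geq1/2$. Every $y\in\Sigma_0$ has $\dim(X\cap yX)\geq\dim X-h>0$.

\textbf{Case 1:} $\dim X<3h$. Each $y\in\Sigma_0$ is a ratio of two elements of $X$, so $|\Sigma_0|\leq p^{6h}$.

\textbf{Case 2:} $\dim X\geq3h$. For $y\in\Sigma_0$, both $X\cap yX$ and $X+yX$ are admissible. The inequality for $\Psi$ shows that both are minimisers, and so $X\cap yX=X$. Thus $\Sigma_0$ lies in the proper subfield $\{y:yX\subset X\}$.
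\end{proof}

\subsection{Reducing the displacement}

For a filtration $f$ and a random element $Y$ of $\Gamma$, put
$$\sigma(Y,f):=\E\dist(Yf,Y'f)^2,$$
where $Y'$ is an independent copy of $Y$. The second lemma makes $\sigma$ much smaller, at little cost in deficiency. It combines Enflo's cube inequality \cite{Enflo} with Ar\i kan's polar transform \cite{Arikan}, taken in the Reed--Muller order of \cite{AY}.

\begin{lemma}\label{lem:reduce}
Given $Y$, $f$ and integers $a,b\geq1$, there are $Y^*$ and $f^*$ such that
$$\dist(f,f^*)^2\leq2^a\sigma(Y,f),\qquad\sigma(Y^*,f^*)\leq2^{a-b+3}\sigma(Y,f),$$
$$D(Y^*)\leq3\cdot2^{a+b}\binom{a+b}{a}^{-1}D(Y).$$
\end{lemma}

\begin{proof}
Let $Y_1,Y_2,Y_1',Y_2'$ be independent copies of $Y$. Apply Lemma \ref{lem:CAT}(b) to the quadrilateral with vertices $Y_1Y_2f$, $Y_1'Y_2f$, $Y_1'Y_2'f$, $Y_1Y_2'f$. As $\Gamma$ is abelian, this gives $\sigma(Y_1Y_2,f)\leq2\sigma(Y,f)$. So, if $Z$ is the ratio of two independent products of $2^{a-1}$ independent copies of $Y$, then
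$$\E\dist(Zf,f)^2\leq R:=2^{a-1}\sigma(Y,f).$$

Let $M_0=Zf$, and let $M_{i+1}$ be the midpoint of two independent copies of $M_i$. By Lemma \ref{lem:CAT}(a), $\E\dist(M_i,f)^2\leq R$ for all $i$. By Lemma \ref{lem:CAT}(c), the mean square distance between two independent copies of $M_i$ is at least $2\Var M_i$. Part (a), with $h=\bar M_i$, then gives $\Var M_{i+1}\leq\frac12\Var M_i$. Put $f^*=\bar M_b$. We have
$$\dist(f,f^*)^2\leq R,\qquad\E\dist(M_b,f^*)^2\leq2^{-b}R.$$

The filtration $M_b$ is built from $2^b$ independent copies of $Z$. Call one of them $Z_0$, and let $\omega$ record the ratios of the others to $Z_0$. Midpoints commute with the action of $\Gamma$, so $Z_0^{-1}M_b$ is a function of $\omega$. Let $Y_\omega$ be $Z_0^{-1}$ conditioned on $\omega$. The triangle inequality gives
\begin{equation}\label{var}
\E_\omega\,\sigma(Y_\omega,f^*)\leq4\,\E\dist(Z_0^{-1}f^*,Z_0^{-1}M_b)^2\leq2^{a-b+1}\sigma(Y,f).
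\end{equation}

It remains to bound $\E_\omega D(Y_\omega)=\log|\Gamma|-\HH(Z_0|\omega)$. Take independent copies $Y_u$ of $Y$, indexed by the subsets $u$ of $\{1,\dots,a+b\}$. For each such subset $I$, put
$$P_I:=\prod_{u\subset I}Y_u^{(-1)^{|u|}}.$$
The map $(Y_u)\mapsto(P_I)$ is a bijection, by M\"obius inversion. List the sets $I$ in order of decreasing size. By the chain rule,
$$2^{a+b}D(Y)=\sum_I\big(\log|\Gamma|-\HH(P_I\,|\,\text{all earlier }P_{I'})\big),$$
and every term is non-negative.

Suppose that $|I|=a$. As $v$ runs over the subsets of the complement of $I$, the variables
$$Z_v:=\prod_{u\subset I}Y_{u\cup v}^{(-1)^{|u|}}=\prod_{v'\subset v}P_{I\cup v'}^{(-1)^{|v'|}}$$
are $2^b$ independent copies of $Z$. Here $Z_\emptyset=P_I$, and the ratios $Z_v/Z_\emptyset$ are determined by the earlier $P_{I'}$. So the term indexed by $I$ is at least $\E_\omega D(Y_\omega)$. Hence
\begin{equation}\label{def}
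\binom{a+b}{a}\E_\omega D(Y_\omega)\leq2^{a+b}D(Y).
\end{equation}
By Markov's inequality, there is $\omega$ for which neither $\sigma(Y_\omega,f^*)$ nor $D(Y_\omega)$ exceeds three times its mean. Take $Y^*=Y_\omega$, and use \eqref{var} and \eqref{def}.
\end{proof}

\subsection{Conclusion of the proof}

Let $0<\epsilon\leq1/50$. We may assume that $\delta^2\log q$ is large in terms of $p$ and $\epsilon$, as \eqref{main1} is trivial otherwise. Suppose that $\dim V\leq4n/5$ and that $A=\Gamma\cap V$ has size $e^{-\kappa}|\Gamma|$. We shall prove that
\begin{equation}\label{goal}
\kappa+1\gg\delta^{41\epsilon}\log N.
\end{equation}
The right side is at least $\delta^2\log q$, so the term $1$ may then be dropped. Lemma \ref{lem:spread}, applied with both sets equal to $\Gamma$, gives \eqref{main1} with $82\epsilon$ in place of $\epsilon$. This is enough.

Let $r_0$ be an integer which is large in terms of $\epsilon$. Take $\eta=2^{-r_0}/20$, $L=\log(2/\delta)$ and $K=e^\kappa$ in Lemma \ref{lem:sample}, so that $T\ll\delta^{-\epsilon}$. If $(T+1)\kappa>\frac12\log N$, then \eqref{goal} holds. Otherwise $|A|/K^T\geq N^{1/2}$, because $|\Gamma|\geq N$, and the lemma applies. It provides $S$ and $W$, where $w:=\dim W$ satisfies $\delta n/4\leq w\leq8n/9$.

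Let $Y_0$ be uniform on $S$. Extend a basis of $W$ to a basis of $F$, and let $f^{(0)}$ be the filtration with $x_i=1$ on the basis of $W$ and $x_i=0$ elsewhere. Then $\dist(f^{(0)},gf^{(0)})^2=\rho_W(g)$, and so
$$\sigma(Y_0,f^{(0)})\leq2^{-r_0}w,\qquad D(Y_0)\ll\delta^{-\epsilon}(\kappa+1).$$

Given a pair with $\sigma(Y,f)\leq2^{-r}w$, for an integer $r\geq r_0$, apply Lemma \ref{lem:reduce} with $a=\lfloor r/2\rfloor$ and $b=a+\lceil2\epsilon r\rceil$. The new pair satisfies the same bound, with $r$ replaced by
$$r^*=r+\lceil2\epsilon r\rceil-3\in[(1+\epsilon)r,\,2r].$$
The filtration moves by at most $2^{-r/4}\sqrt w$. The standard entropy bound for binomial coefficients shows that the deficiency is multiplied by at most
$$3(a+b+1)2^{(b-a)^2/(a+b)}\leq3(3r+1)2^{9\epsilon^2r}\leq2^{10\epsilon^2r}\leq2^{10\epsilon(r^*-r)}.$$
Start from $(Y_0,f^{(0)})$, and stop as soon as $2^r\geq(240/\delta)^2$. At that point $2^r\ll\delta^{-4}$. Since $r_0$ is large, we arrive at a pair $(Y,f)$ with
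$$\sigma(Y,f)\leq\Big(\frac{\delta}{240}\Big)^2w,\qquad\dist(f,f^{(0)})\leq\frac{\sqrt w}{20},\qquad D(Y)\ll\delta^{-41\epsilon}(\kappa+1).$$

We now return to subspaces. For $\frac13\leq s\leq\frac23$, working in a common basis gives
$$\rho(f_s,W)\leq9\dist(f,f^{(0)})^2\leq w/40.$$
As $n-w\geq w/8$, both the dimension and the codimension of $f_s$ are at least $w/10\geq\delta n/40$. In the same way, any filtration $f'$ satisfies
$$\int\rho(f_s,f'_s)\,ds=\sum_i|x_i-x_i'|\leq\sqrt n\dist(f,f').$$
So there is $s\in[\frac13,\frac23]$ for which $X=f_s$ satisfies
$$\E\,\rho_X(Y/Y')\leq3\sqrt{n\,\sigma(Y,f)}\leq\delta n/80.$$
Fix a value $y'$ of $Y'$ such that $g=Y/y'$ satisfies $\E\,\rho_X(g)\leq\delta n/80$.

Apply Lemma \ref{lem:atom} with $h=\delta n/80$. If $\Sigma$ is a proper subfield, then $|\Gamma\cap\Sigma|\leq|\Gamma|/N$. Otherwise $|\Sigma|\leq N^{6/80}$. In both cases $|\Gamma\cap\Sigma|\leq|\Gamma|/N^{1/2}$. Conditioning on whether $g\in\Sigma$, we obtain
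$$D(Y)=D(g)\geq\tfrac14\log N-\log2.$$
Comparing this with the upper bound for $D(Y)$ proves \eqref{goal}, and with it Theorem \ref{thm:main}. \qed

\end{document}
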